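# The exact amenability threshold for directed groups, and a non-amenable automaton group of polynomial activity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brieussel proved that a group with property $\mathcal{DP}$ and amenable directed part is amenable if its valencies satisfy $d_k=o(\log k)$, and asked whether a growth condition is needed. We show that the exact condition is $\sum 1/d_k=\infty$. For every other sequence there is a non-amenable example with finite directed part. By adapting the method to the binary tree, we also construct a non-amenable automaton group of polynomial activity, which answers a question of Sidki.

## 1. Introduction

Let $d_k\ge2$ and $X_k=\{0,\dots,d_k-1\}$ for $k\geq 0$. Following [B2], a group $\Gamma_0$ has **property $\mathcal{DP}$** with valencies $(d_k)$ if there are groups $\Gamma_k=\langle A_k,H_k\rangle$ such that:

- $A_k$ is finite and acts transitively on $X_k$, and $H_k$ is finitely generated;
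- there is an isomorphism $\Gamma_k\cong\Gamma_{k+1}\wr_{X_k}A_k$ under which each $a\in A_k$ equals $(e,\dots,e)a$, and each $h\in H_k$ has the form
$$h=(h',a_1,\dots,a_{d_k-1})\rho,\qquad h'\in H_{k+1},\quad a_x\in A_{k+1},\quad \rho\in A_k\text{ fixing }0.$$

### Previous results

Directed groups of bounded valency are amenable [B1]. The main theorem of [B2] states that $\Gamma_0$ is amenable if $H_0$ is amenable and $d_k/\log k\to0$. In [B2, §4.1], Brieussel asks whether amenability of $H_0$ alone suffices.

Juschenko, Nekrashevych and de la Salle [JNS] later proved an amenability criterion based on recurrence of Schreier graphs; see also [JMMS]. It applies, with arbitrary valencies, to groups of bounded activity with amenable groups of germs. This does not settle Brieussel's question, because $h$ may have $d_k$ non-trivial sections at level $k+1$.

There is a parallel question for regular trees. A tree automorphism is *finite-state* if it has finitely many distinct sections. It has *polynomial activity*, of degree at most $r$, if it has $O(n^r)$ non-trivial sections at level $n$. Sidki [S1, S2] showed that the finite-state automorphisms of polynomial activity form a group without non-abelian free subgroups, and asked whether it is amenable. Amenability is known in degree $0$ [BKN], degree $1$ [AAV1] and degree $2$ [AAV2], and for contracting subgroups (see [MNZ]). The degree $0$ case is also a corollary of [B2].

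### New results

**Theorem A.** *Let $(d_k)$ be any sequence of integers $d_k\geq2$.*

1. *If $\sum 1/d_k=\infty$, then every group with property $\mathcal{DP}$, valencies $(d_k)$ and $H_0$ amenable is amenable.*
2. *If $\sum1/d_k<\infty$, then there is a non-amenable group with property $\mathcal{DP}$, valencies $(d_k)$ and $H_0$ finite, acting faithfully on its tree. If the sum is below an absolute constant, one can take $A_k=\mathrm{Alt}(d_k)$ and $|H_k|=2$ for all $k$.*

Thus Brieussel's theorem holds for $d_k\sim k\log k$ and fails for $d_k\sim k\log^2k$. In particular, his question has a negative answer.

**Theorem B.** *On every alphabet with at least two letters, there is a non-amenable group generated by a finite automaton of polynomial activity.*

The degree we obtain is large, and we do not determine the least possible degree.

The proof of A(1) is a Hilbert space version of Brieussel's recursion. Its condition is the one suggested by the recurrence criterion and the resistance estimates of [AV]. The main new results are A(2) and B, since failure of recurrence does not by itself imply non-amenability. We prove them by testing Følner sets against recursively defined bounded functions, in the spirit of the recent proof that Thompson's group $F$ is non-amenable [O]. No result of [O] is used.

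### Notation

Groups act on trees on the right. The section $g_v$ is defined by $(vw)^g=v^gw^{g_v}$, so
$$(gh)_v=g_v\,h_{v^g}.$$
For a function $f$ on a group, $f\circ s$ denotes $g\mapsto f(sg)$. For a prefix-free set $L$ of words, $s^{[L]}$ is the automorphism that acts as $s$ below each vertex of $L$ and trivially elsewhere. We write $s^{[v]}$ when $L=\{v\}$. The symbol $\operatorname{avg}$ denotes a uniform average.

## 2. Proof of Theorem A(1)

The maps $h\mapsto h'$ are homomorphisms $H_k\to H_{k+1}$. Fix $K$ and $\varepsilon>0$. The image of $H_0$ in $H_K$ is amenable. Hence there is a unit vector $\eta_K\geq0$ in $\ell^2(\Gamma_K)$ that is moved by at most $\varepsilon$ by the images of a fixed finite generating set of $H_0$.

Let $P_k$ be the orthogonal projection of $\ell^2(\Gamma_k)$ onto the left $A_k$-invariant vectors. Given a unit vector $\eta_{k+1}\geq 0$, put $\xi_{k+1}=P_{k+1}\eta_{k+1}/\|P_{k+1}\eta_{k+1}\|$ and define the unit vector
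$$\eta_k\big((g_x)_x\,\sigma\big)=|A_k|^{-1/2}\,\eta_{k+1}(g_0)\prod_{x\ne0}\xi_{k+1}(g_x).$$
Since $\xi_{k+1}$ is $A_{k+1}$-invariant,
$$\|\eta_k\circ h-\eta_k\|=\|\eta_{k+1}\circ h'-\eta_{k+1}\|\qquad(h\in H_k).$$
So the generators of $H_0$ move $\eta_0$ by at most $\varepsilon$.

For $a\in A_k$, the inner product $\langle\eta_k\circ a,\eta_k\rangle$ equals $1$ if $a$ fixes $0$. Otherwise it equals $\langle\eta_{k+1},\xi_{k+1}\rangle^2=\|P_{k+1}\eta_{k+1}\|^2$. Averaging over $a$ gives
$$1-\|P_k\eta_k\|^2=\Big(1-\frac1{d_k}\Big)\big(1-\|P_{k+1}\eta_{k+1}\|^2\big).$$
Therefore $A_0$ moves $\eta_0$ by at most $2\prod_{k<K}(1-1/d_k)^{1/2}$, which tends to $0$ as $K\to\infty$. The regular representation of $\Gamma_0$ has almost invariant vectors, so $\Gamma_0$ is amenable. ∎

## 3. Proof of Theorem A(2)

### 3.1. Expanders

We use Kassabov's theorem [K]: the groups $\mathrm{Alt}(d)$ have generating sets of bounded size whose Cayley graphs are $\epsilon$-expanders, for an absolute $\epsilon>0$. This means that every set $U$ of at most half the vertices has at least $\epsilon|U|$ neighbours outside $U$.

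**Lemma 3.1.** *There are constants $q\geq2$ and $M$ such that, for every $d\ge5$, the group $A=\mathrm{Alt}(d)$ has generators $s_1,\dots,s_q$ with $s_j^2=e$ and the following property. Let $\Gamma\geq A$, let $f:\Gamma\to[0,1]$, and put $\bar f=\operatorname{avg}_{a\in A}f\circ a$. Then there are functions $\theta_j$ on $\Gamma$ with*
$$f-\bar f=\sum_{j=1}^q\theta_j,\qquad \theta_j\circ s_j=-\theta_j,\qquad|\theta_j|\le M.$$

*Proof.* Every element of $A$ is a product of four elements of $A$ of order at most $2$. Indeed, write it as $\tau_1\tau_2$ with $\tau_i\in \mathrm{Sym}(d)$ and $\tau_i^2=e$. If the $\tau_i$ are odd, choose a transposition $t_i$ occurring in $\tau_i$ and write the element as $(\tau_1t_1)(t_1t_2)(t_2\tau_2)$. If $t_1t_2$ is a $3$-cycle, write it as $(t_1t)(tt_2)$ with a disjoint transposition $t$.

Factoring Kassabov's generators in this way gives $s_1,\dots,s_q$ with $\sum_j|s_jU\triangle U|\ge\epsilon|U|$ whenever $|U|\le|A|/2$. Applying this to level sets gives, for every $\varphi:A\to\mathbb R$,
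$$\|\varphi-\operatorname{median}\varphi\|_1\le\epsilon^{-1}\sum_j\|\varphi-\varphi\circ s_j\|_1.$$

Now work on one coset $Ag$. There $f-\bar f$ has mean zero and is bounded by $1$. So the functional $(\varphi-\varphi\circ s_j)_j\mapsto\langle f-\bar f,\varphi\rangle$ is well defined, with norm at most $\epsilon^{-1}$ for the $\ell^1$ norm. By Hahn–Banach, $f-\bar f=\sum_j(\psi_j-\psi_j\circ s_j)$ with $|\psi_j|\le\epsilon^{-1}$. Take $\theta_j=\psi_j-\psi_j\circ s_j$. ∎

### 3.2. The groups

Assume for now that $d_k\ge6q$ for all $k$. Let $A_k=\mathrm{Alt}(X_k)$, with generators $s_{k,1},\dots,s_{k,q}$ from Lemma 3.1. Choose disjoint sets
$$Y_{k,0},\dots,Y_{k,q}\subset X_k\setminus\{0\}$$
of size $b_k=\lfloor d_k/(3q)\rfloor$. Note that $2(1+qb_k)\le d_k-2$, and that $A_k$ is $(d_k-2)$-transitive.

Let $A_k$ act at the root of the tree with alphabets $X_k,X_{k+1},\dots$. Define an involution $h_k$ of this tree, fixing the first level, by
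$$(h_k)_0=h_{k+1},\qquad (h_k)_y=s_{k+1,j}\quad(y\in Y_{k,j},\ 1\le j\le q),$$
with all other first-level sections trivial. In particular, $h_k$ acts trivially below $Y_{k,0}$. Put $H_k=\langle h_k\rangle$ and $\Gamma_k=\langle A_k,h_k\rangle$.

**Lemma 3.2.** *We have $\Gamma_k=\Gamma_{k+1}\wr A_k$, so $\Gamma_0$ has property $\mathcal{DP}$.*

*Proof.* The inclusion $\subset$ is clear. For the converse we use the standard commutator argument, as in [B2].

Fix $x\in X_k$ and two non-commuting generators $s,s'$ among the $s_{k+1,j}$. By multiple transitivity, there are two $A_k$-conjugates of $h_k$ whose non-trivial first-level sections overlap only at $x$, where they are $s$ and $s'$. Their commutator is $[s,s']^{[x]}$.

So the subgroup $\{a\in A_{k+1}:a^{[x]}\in\Gamma_k\}$ is non-trivial. It is normal in $A_{k+1}$, because each $s_{k+1,j}$ is the section at $x$ of an $A_k$-conjugate of $h_k$. By simplicity it is all of $A_{k+1}$. Cancelling the side sections of $h_k$ now gives $h_{k+1}^{[0]}\in\Gamma_k$, and the lemma follows. ∎

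### 3.3. The recursion

For a function on $\Gamma_k$, a bar denotes its average under left multiplication by $A_k$. We will construct a bounded function $u$ with $\bar u<1/3$ everywhere and $u+u\circ h_0\ge1$ on a prescribed finite set. That set then cannot be almost invariant.

Define
$$\phi(z)=\begin{cases}z^2,&z\le0,\\ z^2/4,&z\ge0,\end{cases}\qquad\qquad\Pi(z)=\begin{cases}z,&z\in[-1,2],\\2,&z\notin[-1,2].\end{cases}$$
Note that $\Pi$ also sends values below $-1$ to $2$. For $r>0$ and real $z,z',t$, we have
$$z+z'\ge1\ \Longrightarrow\ \Pi(z)+\Pi(z')\ge1,\tag{1}$$
$$\phi(\Pi(rz+t))\le\phi(rz+t)\le r^2\phi(z)+r\phi'(z)t+t^2.\tag{2}$$
For (1), if either value is changed then it becomes $2$, while the other is at least $-1$ after applying $\Pi$. For (2), use $\phi(-1)=\phi(2)=1$, the homogeneity of $\phi$, and the fact that $\phi'$ is $2$-Lipschitz.

**Lemma 3.3.** *There is an absolute constant $C_0$ with the following property. Let $p\in[\frac1{100},\frac1{50}]$, and let $u:\Gamma_{k+1}\to[-1,2]$ satisfy $\overline{\phi(u)}\le p$. Then there is $\tilde u:\Gamma_k\to[-1,2]$ such that $\overline{\phi(\tilde u)}\le p+C_0/d_k$ and, for all $g\in\Gamma_k$,*
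$$u(g_0)+u(h_{k+1}g_0)\ge1\ \Longrightarrow\ \tilde u(g)+\tilde u(h_kg)\ge1.$$

*Proof.* Put $f=\phi(u)$ and write $f-\bar f=\sum_j\theta_j$ as in Lemma 3.1. For a function $\psi$ on $\Gamma_{k+1}$, let $m_j\psi(g)=\operatorname{avg}_{y\in Y_{k,j}}\psi(g_y)$. Define functions on $\Gamma_k$ by
$$\alpha=m_0f,\qquad\beta=m_0\bar f,\qquad N=\sum_{j=1}^q(m_0\theta_j-m_j\theta_j),$$
$$r=\frac{p+\beta}{p+\alpha},\qquad t=\frac{N}{2(p+\alpha)},\qquad \tilde u(g)=\Pi\big(r(g)u(g_0)+t(g)\big).$$

*The implication.* Left multiplication by $h_k$ preserves every $m_0\psi$, and changes the sign of $m_j\theta_j$ for $j\geq1$. Hence it preserves $\alpha,\beta,r$, and
$$N+N\circ h_k=2(\alpha-\beta),\qquad t+t\circ h_k=1-r.$$
Before $\Pi$ is applied, the values at $g$ and $h_kg$ therefore sum to at least $r+(1-r)=1$. Now apply (1).

*The average.* Fix $g^*\in\Gamma_k$ and let $g=ag^*$, with $a$ uniform in $A_k$. By multiple transitivity, the sections of $g$ at $\{0\}\cup\bigcup_jY_{k,j}$ are sampled uniformly without replacement from the list of first-level sections of $g^*$. We bound the expectations of the three terms on the right of (2). All implied constants are absolute.

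For the first term, let $\alpha'$ be the average of $f(g_y)$ over $y\in Y_{k,0}\cup\{0\}$. Then $|\alpha-\alpha'|\le1/b_k$. Conditionally on the set $(Y_{k,0}\cup\{0\})^a$, the mean of $f(g_0)$ is $\alpha'$. Since $\beta\le p$ and $4p\alpha'\le(p+\alpha')^2$,
$$\mathbb E\big[r^2f(g_0)\big]\le\mathbb E\,\frac{4p^2\alpha'}{(p+\alpha')^2}+O(1/b_k)\le p+O(1/b_k).$$

For the other two terms, condition on $0^a$, which determines $g_0$. Then $N$ has mean zero, and $\alpha,\beta,N$ have variance $O(1/b_k)$. This gives $\mathbb E\,t^2=O(1/b_k)$.

The middle term equals $\phi'(u(g_0))\,\chi(\alpha,\beta)N$, where $|\phi'(u(g_0))|\le2$ and
$$\chi(\alpha,\beta)=\frac{p+\beta}{2(p+\alpha)^2}$$
is uniformly Lipschitz on $[0,1]^2$. Under the same conditioning, Cauchy–Schwarz gives
$$\mathbb E[\chi(\alpha,\beta)N]=\mathbb E\big[\big(\chi(\alpha,\beta)-\chi(\mathbb E\alpha,\mathbb E\beta)\big)N\big]=O(1/b_k).$$
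Since $b_k\ge d_k/(6q)$, the lemma follows. ∎

### 3.4. Conclusion

Suppose first that
$$\sum_k\frac1{d_k}\le\min\Big\{\frac1{6q},\frac1{100C_0}\Big\}.\tag{3}$$
Let $F\subset\Gamma_0$ be finite and non-empty, and choose $K$ with $|A_K|\ge100|F|$. Let $u_K$ equal $2$ on $\{g_{0^K}:g\in F\}$ and $0$ elsewhere in $\Gamma_K$. Then $\overline{\phi(u_K)}\le1/100$, and $u_K+u_K\circ h_K\geq1$ on that set.

Applying Lemma 3.3 $K$ times gives $u:\Gamma_0\to[-1,2]$ with $u+u\circ h_0\ge1$ on $F$ and $\overline{\phi(u)}\le1/50$ everywhere. Since $u^2\le4\phi(u)$, we get $\bar u\le2/\sqrt{50}<1/3$.

Suppose that $|sF\triangle F|\le\varepsilon|F|$ for all $s\in A_0\cup\{h_0\}$. Then the averages of $u$ and $u\circ s$ over $F$ differ by at most $2\varepsilon$, so
$$1\le\operatorname{avg}_F(u+u\circ h_0)\le2\operatorname{avg}_F\bar u+6\varepsilon\le\tfrac23+6\varepsilon.$$
Thus $\varepsilon\ge1/18$, and $\Gamma_0$ is not amenable.

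For a general sequence with $\sum 1/d_k<\infty$, carry out this construction on a tail $(d_k)_{k\ge k_0}$ satisfying (3). For $k<k_0$ put
$$A_k=\mathrm{Sym}(X_k),\qquad\Gamma_k=\Gamma_{k+1}\wr A_k,\qquad H_k=H_{k+1}\times A_{k+1}^{d_k-1}.$$
Then $\Gamma_0$ has property $\mathcal{DP}$ with $H_0$ finite, acts faithfully, and contains the non-amenable group $\Gamma_{k_0}$. ∎

## 4. Proof of Theorem B

This section is independent of Section 3, and the notation is reset. The many children of a vertex are replaced by polynomially many descendants. A law of large numbers for these descendants (Lemma 4.3) takes the place of sampling without replacement.

### 4.1. Setting

It suffices to treat the binary alphabet, since additional letters can be fixed and given trivial sections.

We read binary digits in blocks of three. Let $P$ be the automorphism group of the binary tree of depth three, acting on its set $\Sigma$ of eight leaves. The automorphism group $W$ of the infinite binary tree is the group of automorphisms of $\Sigma^*$ whose local permutations lie in $P$. From now on, levels and sections refer to $\Sigma^*$. This regrouping does not affect being finite-state or having polynomial activity.

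Let $\mathcal P\le W$ be the group of finite-state automorphisms of polynomial activity. Let $s\in\mathcal P$, and let $L$ be a prefix-free regular language with polynomially many prefixes of each length. Then $s^{[L]}\in\mathcal P$. Indeed, each section of $s^{[L]}$ is either a section of $s$ or of the form $s^{[L']}$, where $L'$ is one of the finitely many left quotients of $L$. The activity bound follows by counting prefixes and summing over the words of $L$. All languages used below satisfy these hypotheses.

Label the leaves in one half of the depth-three tree by $X=\{0,1,2,3\}\subset\Sigma$, with sibling pairs $\{0,3\}$ and $\{1,2\}$. Let $A=[P,P]$, acting at the root. It preserves both halves, and contains $(\pi,\pi^{-1})$ for every automorphism $\pi$ of a half. So $A$ is transitive on $X$, and it contains an element $\sigma$ that fixes $0$ and exchanges $1$ and $2$.

**Lemma 4.1.** *There is a finitely generated group $G$ with $A\le G\le\mathcal P$ and $G^{[x]}\subset G$ for all $x\in X$.*

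*Proof.* Let $R\le \mathcal P$ be generated by $P$ and the elements $b_\pi=\pi^{[0^*1]}$, $\pi\in P$. These generators have finite order, so $G=[R,R]$ has finite index in $R$ and is finitely generated.

The element $b_\pi$ has section $b_\pi$ at $0$ and section $\pi$ at $1$. Some element of $P$ exchanges $0$ and $1$. Hence each generator $s$ of $R$ is the section at $0$ of some $\hat s\in R$ that fixes the first level and has trivial sections at the letters outside $\{0,1\}$.

For generators $s,t$ we have $[\hat s,\sigma^{-1}\hat t\sigma]=[s,t]^{[0]}$. The subgroup $\{g\in R:g^{[0]}\in G\}$ is normal in $R$, as one sees by conjugating with the $\hat s$. It therefore contains $G$. Conjugating by $A$ handles the other letters of $X$. ∎

Fix a finite symmetric generating set $S_0\supset A$ of $G$, and put
$$\Lambda=0^*\{1,2,3\},\qquad S_1=S_0\cup S_0^{[\Lambda]}.$$
Let $K_j$ be generated by the groups $A^{[v]}$ with $v\in X^i$, $i<j$. It is a finite iterated wreath product, it is transitive on $X^j$, and its sections at level $j$ are trivial.

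There is a constant $C\ge4$ such that, for all $j\geq 1$:

**(W)** Elements of $K_j$ have $S_0$-length at most $C^j$. For $s\in S_1$, the element $s^{[0^j]}$ has $S_1$-length at most $C^j$.

To see this, let $c$ bound the lengths of $s^{[x]}$ for $s\in S_0$ and $x\in X$. Then $s^{[v]}$ has length at most $c^{|v|}$ for $v\in X^*$. An element of $K_j$ is a product of at most $4^j$ elements $a^{[v]}$ with $|v|<j$. Also, $(s^{[\Lambda]})^{[0^j]}$ is the product of $s^{[\Lambda]}$ and $3j$ elements $(s^{-1})^{[v]}$ with $|v|\le j$. So $C=4c$ works.

A *configuration space* is a set $W^I\times Z$ with $I$ and $Z$ finite. Left multiplication by $W$ and the section maps $\omega\mapsto\omega_v$ act on each $W$-coordinate and leave the $Z$-coordinate unchanged.

All measures below are finitely supported probability measures, with distance
$$\|\mu-\nu\|=\sup_{0\le\psi\le1}|\mu(\psi)-\nu(\psi)|.$$
If $\omega$ has law $\mu$, then $\mu_v$ denotes the law of $\omega_v$. We call $\mu$ *$\varepsilon$-invariant under $T$* if $\|s\mu-\mu\|\le\varepsilon$ for all $s\in T$. A word of length $\ell$ in $T^{\pm1}$ then moves $\mu$ by at most $\ell\varepsilon$.

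### 4.2. Invariance far down the zero ray

The bounds (W) give invariance only down to logarithmic depth. The next lemma reaches polynomial depth.

**Lemma 4.2.** *There is a positive integer $\kappa$ such that the following holds for all large $n$, uniformly over configuration spaces. If $\mu$ is $n^{-\kappa}$-invariant under $S_1$, then $\mu_{0^k}$ is $n^{-2}$-invariant under $A$ for every $k\le n^2$.*

*Proof.* Choose $\kappa\ge28\log_4C+14$ and set
$$j=\lceil14\log_4n\rceil,\qquad\varepsilon=C^{2j}n^{-\kappa},\qquad\beta=\big((3j+1)4^{-j}+2\varepsilon\big)^{1/3}.$$
Then $\beta=o(n^{-4})$. By (W) and the definition of $S_1$, the measure $\mu$ and all the measures $\mu_v$, $v\in\Lambda$, are $\varepsilon$-invariant under $K_{2j}$.

For a $[0,1]$-valued function $f$, put
$$\bar f=\operatorname{avg}_{\gamma\in K_j}f\circ\gamma,\qquad \Delta f(\omega)=\operatorname{avg}_{y\in X^j}(f-\bar f)(\omega_y).$$
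We claim that
$$\mathbb P\big(\Delta f(\omega_{0^l})>\beta\big)\le\beta\qquad\text{for all }l\geq 0.\tag{4}$$

Write $\delta=f-\bar f$. For distinct $y,y'\in X^i$ with $i<j$, the function $\delta(\omega_y)\delta(\omega_{y'})$ averages to zero over $K_j^{[y]}\le K_{2j}$. Hence, for $v\in\Lambda$,
$$\mathbb E\big(\operatorname{avg}_{y\in X^i}\delta(\omega_{vy})\big)^2\le4^{-i}+2\varepsilon.$$
Partition $X^j$ into the point $0^j$ and the $3j$ sets $0^{j-1-i}xX^i$, where $i<j$ and $x\in\{1,2,3\}$. By convexity,
$$\mathbb E\,\Delta f(\omega_{0^l})^2\le4^{-j}+3\sum_{i<j}4^{i-j}(4^{-i}+2\varepsilon)\le\beta^3.$$
Chebyshev's inequality gives (4).

Now write $k=tj+r$ with $0\le r<j$, and let $0\le\psi\le1$. Define
$$f_0(\omega)=\psi(\omega_{0^r}),\qquad f_{i+1}(\omega)=\mathbf 1\{\Delta f_i(\omega)\le\beta\}\,f_i(\omega_{0^j}).$$
By (4), $\mu_{0^k}(\psi)\le\mu(f_t)+t\beta$. Also $\mu(f_t)\le\mu(\bar f_t)+\varepsilon$. The indicator is $K_j$-invariant, so
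$$\bar f_{i+1}(\omega)=\mathbf 1\{\Delta f_i(\omega)\le\beta\}\operatorname{avg}_{y\in X^j}f_i(\omega_y)\le\operatorname{avg}_{y\in X^j}\bar f_i(\omega_y)+\beta.$$
Iterating this inequality gives $\mu_{0^k}(\psi)\le\lambda(\psi)+2t\beta+\varepsilon$. Here $\lambda$ is the law of $(\gamma\,\omega_v)_{0^r}$, with $v\in X^{tj}$ and $\gamma\in K_j$ chosen uniformly and independently of each other and of $\omega$.

The measure $\lambda$ does not depend on $\psi$, and it is $A$-invariant because $A^{[0^r]}\le K_j$. So $\mu_{0^k}$ is $(4t\beta+2\varepsilon)$-invariant under $A$. This bound is $o(n^{-2})$. ∎

### 4.3. The generators and a law of large numbers

Put $D=8\kappa+12$ and $L_i=(0^*\{1,2\})^i$. Each $L_i$ is prefix-free. Let $L^-\subset L_{D+1}$ consist of the words with an odd number of $2$'s. Define finite subsets of $\mathcal P$ by
$$S_2=\bigcup_{0\le i<D}S_1^{[L_i]},\qquad S=S_1\cup S_2^{[\Lambda]},$$
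$$F=\{e\}\cup\{h_s:s\in S\},\qquad\text{where } h_s=s^{[\Lambda L^-]}.$$
We will prove that $\langle S\cup F\rangle$ is not amenable. Adding all sections of the generators then gives the automaton in Theorem B.

Fix a large $n$ and put $m=Dn+1\le n^2$. Let
$$\Omega_i=\{0^{k_1}x_1\cdots0^{k_i}x_i:\ 0\le k_l<n,\ x_l\in\{1,2\}\}\subset L_i,$$
$$\Omega=\{w\,0^{m-1-|w|}x:\ w\in\Omega_D,\ x\in\{1,2\}\}\subset L_{D+1}\cap X^m.$$
Split $\Omega$ into the equal halves $\Omega^-=\Omega\cap L^-$ and $\Omega^+=\Omega\setminus L^-$. For $g\in W$, define two measures on $W$ by
$$\nu_g^\pm(\theta)=\operatorname{avg}_{w\in\Omega^\pm}\theta(g_w).$$

**Lemma 4.3.** *Let $n$ be large, and let the law of $\omega\in W$ be $n^{-\kappa}$-invariant under $S_2$. Then, for every $\theta:W\to[0,1]$,*
$$\mathbb P\big(|\nu^+_\omega(\theta)-\nu^-_\omega(\theta)|>n^{-D/4}\big)\le2Dn^{-1/2}.$$

*Proof.* For $w\in\Omega_D$ put $Z_w=\theta(\omega_{w0^r1})-\theta(\omega_{w0^r2})$, where $r=m-1-|w|$. For $w\in\Omega_{i-1}$, $1\le i\le D$, define recursively
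$$Z_w=\frac1n\sum_{k<n}V_k(w),\qquad V_k(w)=\tfrac12\big(Z_{w0^k1}-Z_{w0^k2}\big).$$
Then $Z_\emptyset=\nu^+_\omega(\theta)-\nu^-_\omega(\theta)$. For $w\in\Omega_i$, the variable $Z_w$ is a function of $\omega_w$, and this function depends only on $i$ and $|w|$.

Let $T_i=\operatorname{avg}_{w\in\Omega_i}Z_w^2$, so that $T_D\le1$ and $T_0=Z_\emptyset^2$. It suffices to prove, for $1\le i\le D$ and $R>0$, that
$$\mathbb P\big(T_i\le R,\ T_{i-1}>Rn^{-1/2}\big)\le2n^{-1/2}.\tag{5}$$
The lemma then follows by summing over $i$ with $R=n^{-(D-i)/2}$.

Regard the $V_k$ as vectors in $\ell^2(\Omega_{i-1})$, with normalized counting measure. Then $\sum_k\|V_k\|^2\le nT_i$. Put
$$U_k=V_k\cdot\mathbf 1\Big\{\sum_{k\le l<n}\|V_l\|^2\le nR\Big\}.$$
We always have $\sum_k\|U_k\|^2\le nR$. If $T_i\le R$, then $U_k=V_k$ for all $k$.

Consider the configuration $\zeta=(\omega_w)_{w\in\Omega_{i-1}}$. Multiplying $\omega$ by $s^{[L_{i-1}]}$ multiplies $\zeta$ by $s$. So the law of $\zeta$ is $n^{-\kappa}$-invariant under $S_1$.

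For $k<l$, the inner product $\langle U_k,U_l\rangle$ is a function of $\zeta_{0^k}$, bounded in absolute value by $nR/2$. Multiplying $\zeta_{0^k}$ by $\sigma$ negates $V_k$ and fixes all later $V$'s, so it negates this inner product. Lemma 4.2 therefore gives $|\mathbb E\langle U_k,U_l\rangle|\le R/n$. Consequently
$$\mathbb E\Big\|\frac1n\sum_kU_k\Big\|^2\le\frac{2R}n,$$
and Markov's inequality proves (5). ∎

### 4.4. Passing from scale $n^2$ to scale $n$

Call $E\subset W$ **$(n,p)$-small** if $\mu(E)\le p$ for every measure $\mu$ on $W$ that is $n^{-\kappa-1}$-invariant under $S$. Say that $E$ **covers** $Q\subset W$ if $Fg\cap E\ne\emptyset$ for every $g\in Q$.

**Lemma 4.4.** *The following holds for all large $n$, with $j=\lfloor\log_Cn\rfloor$. Let $p\geq 0$, and let $Q\subset W$ be closed under taking sections. If some $(n^2,p)$-small set $E'$ covers $Q$, then some $(n,p+3j^{-1/2})$-small set covers $Q$.*

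*Proof.* **Step 1: the new set.** Smallness of $E'$ implies that every measure $\nu$ on $W$ satisfies
$$\nu(E')\le p+n^{2\kappa+2}\sum_{s\in S}\|\nu-s\nu\|.$$
Here $\|\nu-s\nu\|=\max_{0\le\theta\le1}\nu(\theta-\theta\circ s)$. Apply the minimax theorem to the convex set of finitely supported measures and the compact convex set $[0,1]^{S\times W}$. It gives functions $\theta_s:W\to[0,1]$ such that, pointwise,
$$\mathbf 1_{E'}\le p+n^{2\kappa+2}\sum_{s\in S}(\theta_s-\theta_s\circ s).\tag{6}$$

Call $g\in W$

- *quiet* if $|\nu_g^+(\theta)-\nu_g^-(\theta)|\le n^{-D/4}$ for all $\theta\in\{\theta_s,\ \theta_s\circ s:s\in S\}$;
- *low* if $\nu_g^+(E')\le p+2|S|/n$.

Let $B=\{0^kx0^{j-k-1}:k<j,\ x\in\{1,2,3\}\}$. Define $E=E_1\cup E_2$, where
$$E_1=\{g:\ g_v\text{ is not quiet for some }v\in B\},$$
$$E_2=\{g:\ g_v\text{ is low for all }v\in B,\text{ and }g_{0^{j+m}}\in E'\}.$$

**Step 2: $E$ covers $Q$.** Suppose that $g\in Q$ and $Fg\cap E=\emptyset$. Let $v\in B$ and $s\in S$. The element $h_s$ fixes $v$ and has section $s^{[L^-]}$ there. Hence, for every $\theta$,
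$$\nu^+_{(h_sg)_v}(\theta)=\nu^+_{g_v}(\theta),\qquad\nu^-_{(h_sg)_v}(\theta)=\nu^-_{g_v}(\theta\circ s).$$
Both $(h_sg)_v$ and $g_v$ are quiet, so
$$\nu^+_{g_v}(\theta_s)\le\nu^-_{g_v}(\theta_s\circ s)+n^{-D/4}\le\nu^+_{g_v}(\theta_s\circ s)+2n^{-D/4}.$$
Integrate (6) against $\nu^+_{g_v}$. Since $D/4=2\kappa+3$, this shows that $g_v$ is low. Then each $(h_sg)_v$ is also low, because it has the same measure $\nu^+$.

No element of $Fg$ lies in $E_2$. It follows that $(hg)_{0^{j+m}}\notin E'$ for every $h\in F$. But each $h\in F$ fixes $0$ and satisfies $h_0=h$, so $(hg)_{0^{j+m}}=h\,g_{0^{j+m}}$. Since $g_{0^{j+m}}\in Q$, this contradicts the assumption that $E'$ covers $Q$.

**Step 3: the measure of $E_1$.** Let $\omega$ have a law $\mu$ that is $n^{-\kappa-1}$-invariant under $S$. By (W), $\mu$ is $n^{-\kappa}$-invariant under $K_j$ and under $S_1^{[0^j]}$.

By transitivity of $K_j$, each $\mu_v$ with $v\in B$ is within $n^{-\kappa}$ of $\mu_{0^{j-1}1}$. The latter measure is $n^{-\kappa}$-invariant under $S_2$, because $S_2^{[\Lambda]}\subset S$. Lemma 4.3 gives
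$$\mu(E_1)\le3j\big(n^{-\kappa}+4|S|Dn^{-1/2}\big).\tag{7}$$

**Step 4: the measure of $E_2$.** We first show that, for any $Y\subset X^j$ and uniform $\gamma\in K_j$,
$$\mathbb P\big((0^j)^\gamma\in Y,\ B^\gamma\cap Y=\emptyset\big)\le2j^{-1/2}.\tag{8}$$

The vertex $\xi=(0^j)^\gamma$ is uniform in $X^j$. Let $\rho_k$ be the density of $Y$ among the words of $X^j$ that share their first $k$ letters with $\xi$. The probability that $\xi\in Y$ and $\rho_k\le j^{-1/2}$ for some $k$ is at most $j^{-1/2}$, as one sees by stopping at the first such $k$.

Given $\xi$, the set $B^\gamma$ consists of one independent uniform vertex in each of the $3j$ subtrees of $X^*$ that branch off the path to $\xi$. The densities of $Y$ in the three subtrees branching off at level $k$ sum to $4\rho_k-\rho_{k+1}$. So the conditional probability that $B^\gamma$ misses $Y$ is at most
$$\exp\Big(-\sum_{k<j}(4\rho_k-\rho_{k+1})\Big)\le\exp\Big(1-3\sum_{k<j}\rho_k\Big).$$
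If all $\rho_k>j^{-1/2}$, this is at most $e^{1-3\sqrt j}\le j^{-1/2}$. This proves (8).

Let $J$ be the indicator that $\omega_v$ is low for all $v\in B$. Apply (8) to $Y=\{v\in X^j:\omega_v\text{ is not low}\}$, and use the almost invariance of $\mu$ under $K_j$. The probability that $J=1$ and $\omega_{0^j}$ is not low is then at most $2j^{-1/2}+n^{-\kappa}$. Hence
$$\mathbb E\big[J\,\nu^+_{\omega_{0^j}}(E')\big]\le p+2|S|/n+2j^{-1/2}+n^{-\kappa}.\tag{9}$$

Multiplication by $s^{[0^j]}$ does not change $J$. So the configuration $(\omega_{0^j},J)\in W\times\{0,1\}$ has a law that is $n^{-\kappa}$-invariant under $S_1$. Let $w\in X^m$. By Lemma 4.2 and transitivity of $A$ on $X$, replacing the first non-zero letter of $w$ by $0$ changes the law of $(\omega_{0^jw},J)$ by at most $n^{-2}$.

Each $w\in\Omega^+$ has exactly $D+1$ non-zero letters. Replacing them one at a time and averaging over $w$ gives
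$$\mu(E_2)=\mathbb E\big[J\,\mathbf 1_{E'}(\omega_{0^{j+m}})\big]\le\mathbb E\big[J\,\nu^+_{\omega_{0^j}}(E')\big]+(D+1)n^{-2}.\tag{10}$$

By (7), (9) and (10), $\mu(E)\le p+3j^{-1/2}$ once $n$ exceeds a threshold independent of $p$, $Q$ and $E'$. ∎

### 4.5. Conclusion

Put $\eta=1/(4|F|)$. Let $n_i=n_0^{2^i}$ and $j_i=\lfloor\log_Cn_i\rfloor$. Choose $n_0$ so large that Lemma 4.4 holds for all $n\geq n_0$ and
$$\sum_{i\ge0}3j_i^{-1/2}\le\eta,\qquad n_0^{-\kappa-1}\le\eta.$$

Suppose that $\langle S\cup F\rangle$ is amenable. Then it carries a finitely supported measure $\mu$ that is $n_0^{-\kappa-1}$-invariant under $S\cup F$. Let $Q$ be the set of all sections of elements of the support of $\mu$, including those elements themselves. This set is closed under taking sections. It is finite, because the elements are finite-state.

The set $Q$ covers itself, since $e\in F$. By (W) and averaging over $K_{j_i}$, it is $(n_i,\ |Q|/|K_{j_i}|+n_i^{-\kappa})$-small. So it is $(n_i,\eta)$-small for some $i$.

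Applying Lemma 4.4 $i$ times gives an $(n_0,2\eta)$-small set $E$ that covers $Q$. Therefore
$$1\le\sum_{h\in F}\mu\{g:hg\in E\}\le|F|\big(\mu(E)+\eta\big)\le3|F|\eta=\tfrac34.$$
This contradiction proves Theorem B. ∎
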